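\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\tO}{\tilde O}
\newcommand{\qedsymb}{\hfill{\rule{2mm}{2mm}}}
\newenvironment{proof}{\begin{trivlist}
\item[\hspace{\labelsep}{\bf\noindent Proof: }]
}{\qedsymb\end{trivlist}}

\begin{document}

\title{\LARGE\bf Nearly tight bounds for deterministic broadcasting in radio networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study deterministic broadcasting in radio networks whose nodes know the labels of their neighbors. Brito and Vaya proved lower bounds of $\Omega(\sqrt n)$ rounds for networks of radius $2$ and $\Omega(\sqrt{nD})$ rounds for networks of radius $D$. We raise these bounds to $\Omega(\sqrt{n\log n})$ and $\Omega(\sqrt{nD\log(2n/D)})$. We then show that only logarithmic factors remain to be gained: one deterministic protocol completes broadcast in $\sqrt{nD}\,\log^{O(1)}n$ rounds on every network, for every $D$. To our knowledge, the best earlier upper bound for radius $2$ was $O(n^{2/3}\log n)$, and sublinear time was known only for $D=o(\log\log n)$.

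The main tool of the protocol is an adaptive procedure by which nodes of degree at most $\Delta$ hear all their neighbors in $\Delta\log^{O(1)}n$ rounds. Nodes that can already communicate use their links to choose transmission patterns that leave room for the others.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

In the broadcasting problem one node of a network, the {\it source}, holds a message that has to reach all other nodes. The usual measure of a protocol is its {\it round complexity}, expressed in terms of the number $n$ of nodes and the {\it radius} $D$, the largest distance of a node from the source. This paper determines the round complexity of deterministic broadcasting, up to logarithmic factors, in the radio model of \cite{BGI}, \cite{KP04} and \cite{BV}.

{\bf Radio networks.}
A radio network is a connected undirected graph whose nodes work in synchronous rounds. A listening node hears a message when exactly one of its neighbors transmits, and it cannot tell a collision from silence. At the start a node knows only its own label and those of its neighbors.

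We prove that every deterministic protocol needs $\Omega(\sqrt{nD\log(2n/D)})$ rounds on some network of radius $D\ge2$ (Theorem \ref{thm:lower}), and that $\sqrt{nD}\,\log^{O(1)}n$ rounds always suffice (Theorem \ref{thm:upper}). We do not determine the exact power of the logarithm, and we have not optimized it in the upper bound. The protocol uses long messages and unrestricted local computation, both of which the model allows.

\subsection{Related Work}

The model was introduced by Bar-Yehuda, Goldreich and Itai \cite{BGI}, who gave a randomized protocol running in $O(D\log n+\log^2n)$ rounds. Deterministically, depth-first search \cite{A} takes $O(n)$ rounds. Kowalski and Pelc \cite{KP04} showed that the source can do better by coordinating the other nodes. They obtained $O(n^{2/3}\log n)$ rounds for radius $2$ and $o(n)$ rounds for radius $o(\log\log n)$, and they proved a lower bound of $\Omega(n^{1/4})$ for constant radius. Brito and Vaya \cite{BV} improved the lower bound to $\Omega(\sqrt n)$ for radius $2$ and $\Omega(\sqrt{nD})$ for radius $D$, and expressed the belief that their bound was not close to optimal. We know of no later improvement on either side.

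In {\it local broadcast} every node has to reach all its neighbors. For maximum degree $\Delta$, the standard deterministic solution uses strongly selective families and takes $O(\Delta^2\log n)$ rounds \cite{CMS}. Garncarek et al.\ \cite{GJKKM} prove a lower bound for a restricted class of protocols, called quasi-adaptive, and give faster protocols that rely on advice. Time nearly linear in $\Delta$ was known in the geometric SINR model \cite{JKRS}. Lemma \ref{lem:exchange} achieves it in arbitrary graphs without advice.

\section{Earlier techniques and outline of the proof}

The networks of \cite{BV} consist of $\sqrt n$ components joined at the source. An adversary who prefers collisions gives away at most two components per round, and a component that is never given away has to be served by a selective family. Our lower bound follows this plan, with one change: we do not decide in advance which nodes belong to which component. The last component can then choose its $k$ nodes among $\Omega(n)$ candidates, and the selective family needs $\Omega(k\log(n/k))$ sets.

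The upper bound starts, as in \cite{KP04}, from a combination of greedy choices and selective families. Consider radius $2$ and a threshold $k$. The source repeatedly picks a neighbor that has $k$ neighbors not yet covered, which can happen only $n/k$ times. A selective family then informs the nodes of degree at most $k$. If these could acknowledge, the nodes still waiting would be known and would have high degree, and about $n/k$ further picks would cover them. The proof has three components.

The first delivers the acknowledgements in about $k$ rounds instead of $k^2$. It uses the links already established to run a derandomization in the LOCAL model, in the manner of \cite{GHK} and \cite{RG}.

The second removes the need to consult a distant source. The protocol appoints at most $n/k$ local coordinators, called {\it hubs}. In a procedure called a {\it window}, recently appointed hubs merge into groups that do not disturb each other, explore their surroundings, and appoint their successors.

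A window works only if the region it explores is small enough for the time allotted, and the nodes do not know this size. The third component runs windows of all lengths on a fixed timetable and charges the failures to the nodes that cause them. The total is about $kD+n/k$ rounds.

\subsection{Organization of the rest of the paper}

Section \ref{sec:model} gives the model and the definitions. Section \ref{sec:main} states two lemmas and derives the main theorems from them. The lemma behind the lower bound is proved in Section \ref{sec:freeze}. Section \ref{sec:primitives} develops communication primitives, and Section \ref{sec:window} uses them to prove the lemma behind the upper bound.

\section{Description of the model and general definitions}
\label{sec:model}

We use the model of \cite{BV}.
\begin{enumerate}
\item Nodes have distinct labels in $\{0,\dots,N-1\}$, where $N$ is polynomial in $n$. The source has label $0$.
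\item In each round a node transmits or listens. A listener hears a message, together with the label of the sender, if and only if exactly one of its neighbors transmits. Messages may have any length.
\item The action of a node depends only on its label, the labels of its neighbors, and what it has heard in earlier rounds.
\item The source transmits in round $0$. Any other node may transmit only after it has heard a message. The source and such nodes are called {\it informed}.
\end{enumerate}
In our protocol every transmission carries the broadcast message and the round number. So informed nodes share a clock, and broadcast is complete when all nodes are informed. A node informed during a subroutine joins in from the next one.

Logarithms are binary. Increasing $N$ if necessary, we assume $N=2^L$ with $L\ge14$, and $\tO(f)$ stands for $f\cdot L^{O(1)}$. We write $\Gamma(v)$ for the set of neighbors of $v$ and $\Gamma[v]=\Gamma(v)\cup\{v\}$.

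\subsection{Gadgets}

A {\it gadget} of size $s$ rooted at a node $r$ consists of $s$ new nodes, divided into a set $X$ and a set $Y$ of {\it outer} nodes. Every node of $X$ is adjacent to $r$. Every $y\in Y$ is adjacent to a nonempty set $Z_y\subseteq X$, and these sets are disjoint. Attaching new nodes to $r$ alone does not change an execution until $r$ is informed.

\subsection{Hubs and windows}
\label{subsec:hubs}

Fix a power of two $k\le N$. A node is {\it light} if its degree is at most $2k$, and {\it heavy} otherwise. A {\it segment} is a walk all of whose inner nodes are light. In particular, every edge is a segment.

During the protocol a node may be appointed a {\it hub}, may become {\it used}, and may become {\it marked}. These statuses are permanent and known to the node. Initially the source is the only hub and the only marked node, and no node is used. The following invariants will always hold.
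\begin{enumerate}[({I}1)]
\item Every hub other than the source is heavy and owns $k$ used neighbors. Every used node is owned by exactly one hub. Hence there are at most $1+n/k$ hubs.
\item Every hub is marked, every marked node is within distance $5$ of a hub, and a node that is already marked is never appointed.
\end{enumerate}

A {\it window of level} $j\ge0$ is a run of the procedure of Section \ref{sec:window} with parameters
\[
\ell=2^j,\qquad \lambda=k\ell ,
\]
in which some of the hubs are {\it active}. The {\it level-$j$ territory} of a hub is the set of nodes that can be reached from it by at most $R$ consecutive segments, each of length at most $\ell$. Here $R=O(L^2)$ is fixed in Section \ref{sec:window}. The territory of a window is the union of the territories of its active hubs. A window is {\it good} if it has at most $\lambda$ active hubs and its territory has at most $k\lambda$ nodes.

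\section{Main theorems}
\label{sec:main}

The two theorems rest on one lemma each.

\begin{lemma}
\label{lem:gadget}
Let $s$ be sufficiently large. Suppose that a deterministic protocol informs a node $r$ of a network in round $t_0$, where $t_0=-1$ if $r$ is the source. Given any $s$ new labels, we can attach to $r$ a gadget with these labels so that one of its outer nodes is still uninformed after round $t_0+\lfloor\sqrt{s\log s}/100\rfloor$.
\end{lemma}

\begin{lemma}
\label{lem:window}
A window of level $j$ takes $\tO(\lambda)$ rounds and preserves (I1) and (I2). Suppose that it is good, and let $v$ be an active hub or a heavy node within distance $7$ of an active hub. Then the following hold when the window ends.
\begin{enumerate}[(a)]
\item The node $v$ is informed. If a segment of length at most $\ell$ joins $v$ to $v'$, then $v'$ is informed if it is light, and is within distance $7$ of a hub if it is heavy.
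\item The node $v$ is within distance $5$ of a hub.
\item If $v$ is within distance $5$ of an active hub, then $v$ is marked.
\end{enumerate}
\end{lemma}

\begin{theorem}
\label{thm:lower}
Let $2\le D\le n-1$. For every deterministic protocol there is a network with $n$ nodes and radius $D$ on which it needs $\Omega(\sqrt{nD\log(2n/D)})$ rounds. In particular, radius $2$ requires $\Omega(\sqrt{n\log n})$ rounds. This holds even if the labels are $0,\dots,n-1$ and the nodes know $n$ and $D$.
\end{theorem}

\begin{proof}
If $n/D$ is bounded by a constant, the claim follows from the trivial bound $D$. Otherwise set aside the source, and one more node if $D$ is odd. Divide the remaining labels as evenly as possible into $\lfloor D/2\rfloor$ sets, each of size $\Omega(n/D)$.

Apply Lemma \ref{lem:gadget} once for each set. The first root is the source, and each later root is the outer node supplied by the previous application. If $D$ is odd, attach the spare node to the last such outer node. The network has radius $D$. Later attachments do not change the round in which an earlier root is informed. So either some root is never informed, or each gadget adds $\Omega(\sqrt{(n/D)\log(n/D)})$ rounds.
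\end{proof}

\begin{theorem}
\label{thm:upper}
There is a deterministic protocol that completes broadcast in $\tO(\sqrt{nD})$ rounds on every network with $n$ nodes and radius $D$. It needs no knowledge of $n$, $D$ or $N$.
\end{theorem}

\begin{proof}
Suppose first that $N$ and a power of two $k\le n$ are given. The protocol works in {\it steps} $i=1,2,\dots$. Step $i$ consists of one window of level $j$ for each $j$ such that $2^j$ divides $i$, run one after another. The active hubs of this window are those appointed in steps $i-2^j,\dots,i-1$. The source counts as appointed in step $0$. The first $t\ge2$ steps take $\tO(kt\log t)$ rounds. We show that $\tO(D+n/k^2)$ steps suffice.

Let $v$ be heavy or the source, and let $\tau(v)$ be the first step in which a hub within distance $7$ of $v$ is appointed. The first level-$j$ window after step $\tau(v)$ takes place by step $\tau(v)+2^j$, and this hub is active in it. Lemma \ref{lem:window} gives two facts.
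\begin{enumerate}[({P}1)]
\item If this window is good, then by step $\tau(v)+2^j$ the node $v$ is informed, and so is every light node joined to it by a segment of length at most $2^j$. Every heavy node $v'$ so joined has $\tau(v')\le\tau(v)+2^j$.
\item If this window and the next one of level $j$ are good, then $v$ is not appointed after step $\tau(v)+2^{j+1}$.
\end{enumerate}
Fact (P1) is part (a). For (P2), part (b) gives a hub within distance $5$ of $v$ at the end of the first window. This hub was not appointed before step $\tau(v)$, so it is active in one of the two windows. By (c), that window marks $v$, and (I2) applies.

{\bf Calm steps.}
Let $K=8R+8$. The {\it $j$-date} of a node is the first step in which a hub is appointed whose level-$j$ territory contains the node. Call $t\ge0$ {\it calm} if, for every $j$, the interval $[t-K^22^j,\,t+K^22^j]$ contains at most $k2^j$ appointments and the $j$-dates of at most $k^22^j$ nodes.

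For a fixed $j$, each appointment and each date lies in at most $3K^22^j$ of these intervals. By (I1), the condition for $j$ therefore fails for at most
\[
3K^22^j\left(\frac{1+n/k}{k2^j}+\frac{n}{k^22^j}\right)\le\frac{9K^2n}{k^2}
\]
values of $t$. It never fails if $2^j\ge n$. So the number $B$ of steps that are not calm is $\tO(n/k^2)$.

{\bf Claim.} {\it If $t$ is calm, then every level-$j$ window in a step $i$ with $|i-t|\le K2^j$ is good.}

We use downward induction on $j$. All windows with $2^j\ge n$ are good. For smaller $j$, calmness bounds the number of active hubs. It also bounds the territory, provided that every node $z$ of the territory has $j$-date at least $t-K^22^j$.

Suppose that $z$ has an earlier date, given to it by a hub $h_0$, and lies in the territory of the active hub $h$. Then $h_0$ and $h$ are joined through $z$ by a walk made of at most $2R$ segments of length at most $2^j$. Consider $h_0$, $h$ and the heavy nodes of this walk. They cut it into at most $2R$ segments, each of length at most $2R\cdot2^j$. Let $t^*$ be the least value of $\tau$ among these nodes, and let $d=t-t^*$. Since $t^*\le\tau(h_0)$, we have $d>K^22^j$.

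Let $j'$ be the largest integer with $(4R+4)2^{j'}\le d$. Then $d<K2^{j'}$, so $2^{j'}>K2^j>2R\cdot 2^j$. By the induction hypothesis, all level-$j'$ windows in steps $t^*,\dots,t$ are good. Apply (P1) along the walk, from the node that attains $t^*$ to $h$. All the windows involved come after step $t^*$, by its minimality, and we get $\tau(h)\le t^*+2R\cdot2^{j'}$. By (P2), $h$ is appointed no later than step
\[
t^*+(2R+2)2^{j'}\le t-d/2<t-(K+1)2^j\le i-2^j .
\]
So $h$ is not active in step $i$, a contradiction. This proves the claim.

{\bf Following a shortest path.}
Take a shortest path from the source $v_0$ to a node $w$, and let $v_1,\dots,v_m$ be its heavy nodes after $v_0$. They cut it into segments of lengths $\ell_0,\dots,\ell_m$, the last of which ends at $w$ and may have length $0$. Put $t_r=\tau(v_r)$ for $r\le m$, and let $t_{m+1}$ be the step in which $w$ is informed.

Let $t_r+g$ be the first calm step from $t_r$ on, and let $2^j$ be the least power of two with $2^j\ge\max(g,\ell_r,1)$. By the claim, the first level-$j$ window after step $t_r$ is good. By (P1),
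\[
t_{r+1}\le t_r+2\max(g,\ell_r,1).
\]
So either the interval $[t_r,t_{r+1})$ has at most $2\max(\ell_r,1)$ steps, or at least half of its steps are not calm. These intervals cover $[0,t_{m+1})$. Those of the first kind cover at most $2(D+1)$ steps. Among those of the second kind, a minimal subfamily with the same union covers each step at most twice, so the union has at most $4B$ steps. Hence $t_{m+1}\le2(D+1)+4B$.

The protocol thus takes $\tO(kD+n/k)$ rounds, which is $\tO(\sqrt{nD})$ for $k=\Theta(\sqrt{n/D})$. To avoid knowing $k$, interleave independent copies for $k=1,2,4,\dots,N$. To avoid knowing $N$, give the rounds numbered by odd multiples of $2^i$ to an independent copy that assumes $L=2^i$, for each $i\ge4$. Each of these two devices costs a factor $O(L)$.
\end{proof}

\begin{corollary}
For all $2\le D\le n-1$, the round complexity of deterministic broadcasting is $\sqrt{nD}\,\log^{O(1)}n$. There is a constant $c$ such that it is $o(n)$ whenever $D\le n/\log^cn$.
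\end{corollary}

\section{The adversary (Proof of Lemma \ref{lem:gadget})}
\label{sec:freeze}

\begin{definition}[\cite{CMS}]
A family of subsets of an $m$-element set is {\it $(m,k)$-selective} if every nonempty subset with at most $k$ elements meets some member of the family in exactly one element.
\end{definition}

\begin{theorem}[\cite{CMS}]
\label{thm:cms}
If $2\le k\le m/64$, then every $(m,k)$-selective family has at least $\frac k{24}\log\frac mk$ members.
\end{theorem}

Let $T=\lfloor\sqrt{s\log s}/100\rfloor$ and $k=\lfloor\sqrt{s/\log s}\rfloor$. Put $2T+1$ of the new labels in $Y$ and the rest in $X$. A {\it wiring} is a choice of disjoint nonempty sets $Z_y\subseteq X$, $y\in Y$, of size at most $k$. Its {\it pieces} are the sets $\{y\}\cup Z_y$ and the single nodes of $X$ that lie in no $Z_y$. A piece has no outside neighbor other than $r$. So what its nodes do in a round is determined by the piece and the earlier transmissions of $r$.

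The adversary {\it freezes} pieces round by round. A wiring is {\it compatible} if it contains all frozen pieces. We maintain that some wiring is compatible, and that the execution outside the gadget has so far been the same for all compatible wirings. Up to round $t_0$ this holds with nothing frozen. In each of the next $T$ rounds there are three cases.
\begin{enumerate}
\item In some compatible wiring, at least two nodes of $X$ transmit. Freeze the pieces of two of them in this wiring. These two nodes now transmit in every compatible wiring, so $r$ hears nothing.
\item Otherwise, in some compatible wiring exactly one node of $X$ transmits. Freeze its piece. This node now sends the same message in every compatible wiring. No other node of $X$ transmits, because the first case does not apply.
\item Otherwise no node of $X$ transmits in any compatible wiring.
\end{enumerate}
In each case what $r$ hears is independent of the compatible wiring, so the invariant is preserved.

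At most $2T$ pieces are frozen in all. So some $y\in Y$ is not frozen, and the set $X'$ of nodes of $X$ that are not frozen has at least $s-(2T+1)-2Tk\ge s/2$ elements. For $t_0<t\le t_0+T$, let $F_t$ be the set of nodes $x\in X'$ that transmit in round $t$ when their neighbors are $r$ and $y$, the node $r$ acts as in the executions above, and $y$ is silent. For large $s$,
\[
\frac k{24}\log\frac{|X'|}k\ge\frac{k\log s}{48}>T .
\]
By Theorem \ref{thm:cms}, there is a nonempty $Z\subseteq X'$ with $|Z|\le k$ and $|Z\cap F_t|\ne1$ for all these $t$.

Since $|X'|-k\ge|Y|$, some compatible wiring has $Z_y=Z$. In it, as long as $y$ is uninformed, the neighbors of $y$ that transmit in round $t$ are exactly those in $Z\cap F_t$. By induction on $t$, the node $y$ hears nothing up to round $t_0+T$. \qedsymb

\section{Communication primitives}
\label{sec:primitives}

We use the Chernoff bound in the following form. If $S$ is a sum of independent random variables with values in $[0,1]$, and $t\ge6\,{\bf E}S$, then $\Pr[S\ge t]\le2^{-t}$. All combinatorial objects below are chosen canonically, so that all nodes compute the same ones.

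\subsection{Selectors}

The next lemma is standard; see \cite{DGV} for (a) and \cite{BGI}, \cite{CW} for (b).

\begin{lemma}
\label{lem:selector}
\begin{enumerate}[(a)]
\item For every $m\ge1$ there is a sequence of $O(mL)$ sets of labels, the {\it $m$-selector}, with the following property. For every set $S$ of labels with $1\le|S|\le m$ and every label $v$, fewer than $|S|/8$ elements of $S$ fail to be isolated. An element is {\it isolated} if some set of the sequence contains it and no other element of $S\cup\{v\}$.
\item For every family of at most $N$ nonempty sets of labels, there are $O(L^2)$ sets such that each member of the family meets one of them in exactly one element.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $c(m+1)L$ random sets of density $1/(m+1)$. Fix $S$, $v$ and a subset of $S$ of size $\lceil|S|/8\rceil$. One random set isolates an element of this subset with probability at least $|S|/(8e(m+1))$. So all of them fail with probability at most $e^{-cL|S|/(8e)}$. For each size $|S|$ there are at most $N^{|S|+1}2^{|S|}$ choices, and a union bound finishes the proof for large $c$.

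(b) For each $p=1,\frac12,\dots,\frac1N$ take $O(L)$ random sets of density $p$. A set with $\frac1{2|S|}<p\le\frac1{|S|}$ meets $S$ exactly once with probability at least $1/(2e)$. Again use a union bound.
\end{proof}

A set of nodes {\it runs the $m$-selector} if in the $i$-th round those with labels in the $i$-th set transmit. A node that has between $1$ and $m$ neighbors in the set then hears more than $7/8$ of them. To {\it replay} a sequence of rounds is to repeat it with the same transmitters and new messages. Everyone then hears the same neighbors as before.

\subsection{Exchanging messages with all neighbors}

In a round of the LOCAL model, every node sends an arbitrary message to each of its neighbors.

\begin{theorem}[\cite{RG}]
\label{thm:rg}
There is a deterministic LOCAL algorithm that, in any graph with distinct $L$-bit labels, takes $L^{O(1)}$ rounds and colors the nodes with $O(L)$ colors so that every connected component of every color class has diameter $O(L)$.
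\end{theorem}

\begin{lemma}
\label{lem:exchange}
Let $P$ and $Q$ be disjoint sets of informed nodes, each of which knows the set it is in. Suppose that every node of either set has at most $\Delta$ neighbors in the other. Then in $\tO(\Delta)$ rounds every node of either set can deliver a message to all its neighbors in the other.
\end{lemma}

\begin{proof}
We may assume $\Delta\le N$. Let $a=7L$, $b=70L^2$ and $q=b\Delta$, so that $q\le N^2$. Choose a vector $g_u\in{\mathbb Z}_q^b$ for each label $u$. The {\it words} of $u$ are the vectors $g_u+(\sigma,\dots,\sigma)$, where $\sigma\in{\mathbb Z}_q$ is called the {\it shift}. We need two properties.
\begin{enumerate}[(W1)]
\item Words of two different labels agree in at most $a$ positions.
\item Among any $s\le\Delta$ words of different labels, fewer than $s/4$ have $b/2$ or more positions in which they agree with another of these words.
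\end{enumerate}
Independent uniform vectors $g_u$ have both with positive probability. For (W1), two fixed words have $b/q\le1$ agreements in expectation, so they fail with probability at most $2^{-a}=N^{-7}$, and there are at most $N^6$ pairs.

For (W2), expose $s$ fixed words in order, and call an entry a repeat if an earlier word has the same value in that position. Whatever the past, an entry is a repeat with probability at most $\Delta/q=1/b$. So there are fewer than $sb/16$ repeats, except with probability at most $2^{-sb/16}$, and there are at most $N^{3s}$ choices of words. With fewer than $sb/16$ repeats, fewer than $sb/8$ entries agree with another word, which gives (W2).

The procedure works in phases. In a phase each node chooses one of its words. There is a round for each pair $(i,z)$ with $1\le i\le b$ and $z\in{\mathbb Z}_q$, in which the nodes of $P$ whose word has value $z$ in position $i$ transmit. Then $Q$ does the same. One replay tells each node which of the nodes it heard have heard it. An edge between $P$ and $Q$ is {\it resolved} once its ends have heard each other in one phase. Let $F$ be the graph of resolved edges. Replaying all earlier phases simulates a LOCAL round on $F$.

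Before a phase the shifts are chosen as follows. Consider a node $v$, a label $u$ that does not belong to an $F$-neighbor of $v$, and a word of $u$. This triple is {\it bad} if the word has at least $b/2$ agreements in total with the words chosen by the $F$-neighbors of $v$. Suppose the shifts were independent and uniform. Each $F$-neighbor would contribute at most $a$ agreements, by (W1), and $b/q=1/\Delta$ in expectation. So the triple would be bad with probability at most $2^{-b/(2a)}=N^{-5}$. There are at most $N^4$ triples, so the expected number of bad ones is less than $1$.

We now fix the shifts by conditional expectations, as in \cite{GHK}. Apply Theorem \ref{thm:rg} to the graph $F^2$, which joins nodes at distance at most $2$ in $F$, and process the colors in turn. Each component of the current color gathers the triples that depend on its shifts, together with the shifts already fixed in them. It fixes its own shifts so that the conditional expected number of bad triples does not increase. Two components of one color never affect the same triple, since any two $F$-neighbors of $v$ are adjacent in $F^2$. After $L^{O(1)}$ LOCAL rounds all shifts are fixed and no triple is bad.

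Suppose that $v$ has $s\ge1$ unresolved edges. By (W2), more than $3s/4$ of their other ends have more than $b/2$ positions in which they agree with none of the others. The $F$-neighbors of $v$ spoil fewer than $b/2$ of these positions, so $v$ hears each such node. Summing over $v$, fewer than half of the unresolved edges fail in one of the two directions. So $2L$ phases resolve all edges, and a final replay delivers the messages. The time is $L^{O(1)}bq=\tO(\Delta)$.
\end{proof}

We call this procedure an {\it exchange}. Splitting the nodes by each bit of their labels in turn, $L$ exchanges simulate a LOCAL round on any set of informed nodes that induces maximum degree at most $\Delta$.

\subsection{Polls}

In a {\it poll}, an informed node puts a question to its informed neighbors. It learns whether one of them answers yes, and if so it receives a message from one that does. It then sends a closing message to all of them.

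A {\it job} is a set of polls issued at the same time by nodes $x$ with pairwise disjoint sets $\Gamma[x]$. These nodes know a common label, the {\it name} of the job. Jobs pending at the same time must have different names. Unless we say otherwise, a poll is a job by itself and is named after its node. A node with several polls to make issues them one after another.

\begin{lemma}
\label{lem:polls}
Suppose that at most $m$ jobs are issued, each at the start or upon the completion of a poll. Then all can be completed in $\tO(m)$ rounds. Two nodes whose polls are carried out simultaneously are not adjacent and have no common informed neighbor.
\end{lemma}

\begin{proof}
Time is divided into {\it slots} of $O(L)$ rounds. In the first round of a slot, each node that attempts a poll transmits its question and names a {\it helper}. This is a neighbor known to be informed: the first node it heard, or any neighbor in the case of the source.

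There follows a test, with one round for each bit position $i$ and each $\beta\in\{0,1\}$. An attempting node transmits if bit $i$ of its label is $\beta$, and listens otherwise. An informed node that neither attempts nor heard a question transmits throughout. A node that heard itself named as helper transmits a confirmation throughout. An attempting node $x$ {\it passes} if it hears its confirmation whenever it listens.

If $x$ passes, then no neighbor of $x$ attempts, and every informed neighbor heard $x$ and so has no other attempting neighbor. Conversely, $x$ passes if no other node within distance $2$ attempts.

Each node that passes can now talk to its informed neighbors undisturbed. It finds one that answers yes by the binary search of \cite{KP04}. To test a range of labels, it lets the neighbors in the range that answer yes transmit together with the helper, whose message contains its own answer. It hears the helper exactly when no other such neighbor exists. So the poll ends within the slot.

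Attempts are scheduled by selectors, as in conflict resolution on a single channel \cite{KG}. Interleave $L+1$ streams of slots. Stream $j\in\{0,\dots,L\}$ repeats the $2^j$-selector, with one slot per set. Pad so that each repetition spans $2^jW$ consecutive slots and starts at a multiple of $2^jW$, where $W=O(L^2)$. A job that is pending at the start of a repetition attempts its unfinished polls in the slots whose sets contain its name. A job that attempts alone is completed.

Suppose that a job is pending at time $t$. Let $t_j$ be the first start of a repetition of stream $j$ from $t$ on, so that $t\le t_0\le t_1\le\cdots$. Let $m_j$ be the number of jobs pending at $t_j$, and take the least $j$ with $m_j\le2^j$. It exists because there are only $N$ names. At least half of the $m_j$ jobs are completed during this repetition. If $j\ge1$, each of the $m_{j-1}>2^{j-1}$ jobs pending at $t_{j-1}$ is either completed before $t_j$ or is among the $m_j$. So at least $2^j/4$ jobs are completed within $2^{j+1}W$ slots of $t$. For $j=0$ the same holds because of the job pending at $t$. Hence $8Wm$ slots suffice for all jobs.
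\end{proof}

A poll can carry a message over an edge. So Lemma \ref{lem:polls} runs any asynchronous algorithm that sends $m$ messages between informed neighbors in $\tO(m)$ rounds. We apply this to the following result.

\begin{theorem}[\cite{GHS}]
\label{thm:ghs}
In a connected asynchronous network with $p$ nodes, $e$ edges and distinct labels, a spanning tree can be computed deterministically with $O(e+p\log p)$ messages.
\end{theorem}

\section{Procedure Window (Proof of Lemma \ref{lem:window})}
\label{sec:window}

We describe and analyze a good window. Each subroutine is allotted a fixed number of rounds, namely the bound that we prove for it. In a window that is not good, the nodes keep to the same timetable and abandon whatever is unfinished or inconsistent. The permanent statuses change in only two places, where we check (I1) and (I2) for arbitrary windows.

The window grows a set of informed nodes, the {\it skeleton}, which initially consists of the active hubs. The skeleton nodes and their neighbors are {\it covered}. The skeleton grows only in the procedure Cover, which is called $O(L^2)$ times. Each call adds $O(\lambda L)$ nodes, all within distance $9$ of the previous skeleton. So the skeleton has at most $M=O(\lambda L^3)$ nodes.

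Every node counted below can be reached from a covered node by one segment of length at most $\ell$ and at most nine further edges. We fix $R=O(L^2)$ so large that all these nodes lie in the territory. There are then at most $k\lambda$ of them.

\subsection{Procedure Regroup}

This procedure is called at the start of the window and after every change of the skeleton.

First the skeleton runs the $M$-selector. Every other covered node hears a skeleton node and takes it as its {\it parent}. Then the covered nodes run the $2k$-selector. A node is {\it attached} if it is covered, or if it has heard a message in this second run during the present call or an earlier call of the same window. An uncovered attached node takes as its parent the first node that it heard in this way.

The set of attached nodes only grows, and it contains every node that has between $1$ and $2k$ covered neighbors. Following parents leads in at most two steps to a skeleton node, the {\it ancestor}. By replaying the runs, ancestors can send messages to their descendants in $\tO(\lambda)$ rounds.

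The runs also allow {\it sensing}: given a set $S$ of informed nodes, each attached node outside $S$ learns in $\tO(\lambda)$ rounds whether it has a neighbor in $S$. A skeleton node makes a poll. For the other nodes we replay the runs, with the nodes of $S$ transmitting in every round and every sender saying whether it is in $S$. A node fails to hear its parent exactly when it has another neighbor in $S$.

A {\it group} is a connected component of the subgraph induced by the attached nodes. Its name is the least label of its skeleton nodes.

\begin{lemma}
\label{lem:regroup}
In $\tO(\lambda)$ rounds, every group obtains a tree with $\tO(\lambda)$ nodes that contains its skeleton nodes. Every attached node learns the skeleton nodes of its group and their lists of neighbors.
\end{lemma}

\begin{proof}
We use Bor\r{u}vka's method. We build a graph $F$ on attached nodes, starting from the skeleton with no edges. A {\it fragment} is the set of attached nodes whose ancestors lie in one component of $F$. Repeat the following $L$ times.
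\begin{enumerate}
\item Each component of $F$ computes a spanning tree by Theorem \ref{thm:ghs}. With two messages per tree edge, all its nodes learn its skeleton nodes and their neighbors. Ancestors pass this on to their descendants. A fragment is named by its least skeleton label.
\item For each bit position and bit value, apply sensing to the attached nodes whose fragment name has that bit. Every attached node learns whether it is a {\it border} node, that is, whether it has a neighbor in another fragment. Two more sensings tell it its distance, through attached nodes, to the nearest border node, if this is at most $2$.
\item From each skeleton node with such a distance, at most three successive polls trace a path to a nearest border node and on into another fragment. The path is extended through parents to the skeleton and is added to $F$.
\end{enumerate}
Finally perform step 1 once more.

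A path in step 3 has at most five edges, so $F$ always has $O(ML)$ edges, and the time bound follows from Lemma \ref{lem:polls}. A fragment that is not a whole group contains a border node. The ancestor of that node starts a path, which stays in the fragment up to its first border node and then leaves it. So the number of such fragments at least halves in each iteration. It cannot equal $1$, so it ends at $0$.
\end{proof}

A covered neighbor of an attached node belongs to the same group. Hence every attached node knows which of its neighbors are covered. So does every light node, since a light node that is not attached has no covered neighbor. New skeleton nodes will always be added along paths that start at covered nodes. Thus every group contains an active hub, and there are at most $\lambda$ groups.

\subsection{Procedure Cover}

Suppose that the covered nodes hold some {\it offers}, which are pieces of data. In a {\it sweep}, each group sends a token around its tree. The token carries the offers accepted so far. At each skeleton node it examines that node's offers and repeatedly polls the neighbors for an acceptable offer, until there is none or a given budget is exhausted. Our rules of acceptance will be such that an unacceptable offer stays unacceptable. A second tour announces the result to the covered nodes of the group.

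Only attached nodes transmit during a sweep, and different groups are not adjacent. So all tokens move at once, and their polls need no test or scheduling. If each group accepts $O(\lambda)$ offers, a sweep takes $\tO(\lambda)$ rounds.

\begin{lemma}
\label{lem:cover}
Let $\theta>0$. Suppose that each offer consists of a path and a set $T$. The path starts at the holder, consists of informed nodes and has at most $8$ edges, and $T$ is a set of neighbors of its last node. Suppose that some set $Y$ satisfies $|Y|\le2\theta\lambda$ and $|T\setminus Y|\le\theta/2$ for all offers. Then a procedure Cover$(\theta)$, taking $\tO(\lambda)$ rounds, adds $O(\lambda L)$ nodes of these paths to the skeleton so that every $T$ has fewer than $\theta$ uncovered nodes.
\end{lemma}

\begin{proof}
For $\beta=1,2,4,\dots,2N$ do the following. Each group sweeps with budget $\beta$, keeping a list that starts as the set of its covered nodes. It accepts an offer if $T$ has at least $\theta$ nodes outside the list, and then adds $T$ to the list. The nodes of the accepted paths are notified by polls and join the skeleton. Then Regroup is called. Afterwards the list of each old group consists of covered nodes of the new group that contains it.

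For $\beta=1$, at most $\lambda$ offers are accepted in total. For $\beta\ge2$, a group can accept an offer only if it contains a group that exhausted its budget in the previous iteration. It therefore contains at least $(\beta/2)(\theta/2)$ nodes of $Y$. Groups are disjoint, so there are at most $4|Y|/(\beta\theta)\le8\lambda/\beta$ such groups, and they accept at most $8\lambda$ offers in total. This gives the bounds on time and size. The budget $2N$ cannot be exhausted, so no acceptable offer remains at the end.
\end{proof}

\subsection{Procedure Absorb}

Let $X$ be the set of nodes that are covered when Absorb is called. It stays fixed during the call.
\begin{enumerate}
\item Each $x\in X$ offers $\Gamma(x)$, with the trivial path. Call Cover$(k)$; Lemma \ref{lem:cover} applies with $Y$ equal to the territory. Now each $x\in X$ has fewer than $k$ uncovered neighbors.
\item Let $Q$ consist of the uncovered nodes that have a neighbor in $X$ and either are light or have at most $k$ neighbors in $X$. These nodes were attached when the call began, and all nodes attached at that time know their neighbors in $X$. So the nodes of $Q$ know that they are in $Q$. Perform an exchange between $X$ and $Q$ with $\Delta=2k$, in which the nodes of $Q$ send their degrees.
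\item For $\theta=k/2,k/4,\dots,1$, each $x\in X$ offers the set of its uncovered neighbors outside $Q$, and Cover$(\theta)$ is called.
\end{enumerate}
At the start of an iteration of step 3, each offered set has fewer than $2\theta$ nodes. Each of these nodes has more than $k$ neighbors in $X$. So the union $Y$ of the sets has at most $2\theta|X|/k\le2\theta\lambda$ nodes, and Lemma \ref{lem:cover} applies. At the end the sets are empty. This proves the following.

\begin{lemma}
\label{lem:absorb}
Absorb takes $\tO(\lambda)$ rounds and covers every heavy node with more than $k$ neighbors in $X$. Afterwards each $x\in X$ has fewer than $k$ uncovered neighbors. They all lie in $Q$, and $x$ knows which of them are heavy.
\end{lemma}

Right after Absorb we may call a procedure Reach$(r)$. All informed nodes run the $2k$-selector $r+1$ times. Let $H$ be the graph formed by the edges between informed light nodes and the edges between $X$ and the light nodes of $Q$. By Lemma \ref{lem:exchange}, a LOCAL round on $H$ takes $\tO(k)$ rounds.

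A light node within distance $r$ in $H$ of a covered node is {\it reached}. It finds a shortest such path and takes its covered end as its {\it proxy}. Covered nodes are their own proxies. Reach$(r)$ takes $\tO(kr)$ rounds, and so does sending messages between all reached nodes and their proxies. We note two properties.
\begin{itemize}
\item Every light node joined to $X$ by a segment of length at most $r$ is reached. Indeed, the nodes of the segment after the first are informed by the selectors, and the second node is covered or lies in $Q$.
\item All light neighbors of a reached node are informed, so it learns which of its neighbors are heavy.
\end{itemize}

\subsection{Procedure Extend}

\begin{lemma}
\label{lem:extend}
Let $X$ be the set of covered nodes. A procedure Extend, taking $\tO(\lambda)$ rounds, covers every heavy node that is joined to $X$ by a segment of length at most $8$.
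\end{lemma}

\begin{proof}
Call Absorb and Reach$(7)$, and let $U$ consist of $X$ and the reached nodes. The set $U$ and the paths to the proxies stay fixed from now on. The {\it targets} of $u\in U$ are its heavy neighbors that are currently uncovered. Each $u$ knows its targets and has at most $2k$ of them. It suffices to cover all targets.

For $\theta=2k,k,\dots,1$ we reduce the number of targets of each $u$ from at most $\theta$ to less than $\theta/2$. Offers are held by proxies.
\begin{enumerate}
\item The set $U$ runs the $k$-selector. The uncovered heavy nodes that hear a message then {\it announce} their lists of neighbors by running the $2k$-selector. Each $u$ has at most $\theta$ announcing neighbors, so it misses fewer than $\theta/8$ of them.
\item Each $u$ offers the set of its targets that it did not hear, with the path from its proxy. Let $Y$ be the set of all targets that did not announce. Each of them has more than $k$ neighbors in $U$, so $|Y|\le\theta|U|/k\le\theta\lambda$. Each offered set has fewer than $\theta/8$ nodes outside $Y$. So we may call Cover$(\theta/2)$. It leaves each $u$ with fewer than $\theta/2$ targets that it did not hear.
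\item For each target $y$ that it heard, $u$ offers $\Gamma(y)$, with the same path extended to $y$. Call Cover$(k)$, with $Y$ equal to the territory. Each such $y$ now has fewer than $k$ uncovered neighbors. Being heavy, it has more than $k$ covered ones. Call Absorb, which covers it.
\end{enumerate}
After the iteration with $\theta=1$ no target is left. The procedure calls Cover $O(L^2)$ times.
\end{proof}

\subsection{Marking and appointing hubs}

After the initial call of Regroup, the window consists of five stages.

{\bf Stage 1: exploring and marking.}
Call Extend eight times. Every heavy node within distance $8$ of an active hub is now covered, because its path from the hub splits into at most eight segments.

Let $S_0$ be the set of active hubs. For $r=1,\dots,5$, the set $S_{r-1}$ runs the $2k$-selector, and then sensing is applied to it. Let $S_r$ consist of $S_{r-1}$ and the nodes that detect a neighbor in it. Light nodes do so through the selector and covered nodes through sensing. So $S_5$ is the set of nodes within distance $5$ of an active hub. These nodes become marked, which proves part (c).

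In an arbitrary window, a node joins $S_r$ only if it hears a neighbor in $S_{r-1}$, or if it loses in a replay a message that it heard before. In both cases it has a neighbor in $S_{r-1}$. So (I2) is preserved.

{\bf Stage 2: finding informed heavy nodes.}
Call Absorb and Reach$(\ell)$. From now on the skeleton and the groups stay fixed. Let $W$ be the set of reached nodes that have a heavy neighbor. Repeat the following $L+2$ times.
\begin{enumerate}
\item All informed heavy nodes run the $2k$-selector, sending their lists of neighbors and saying whether they are marked. A node $u\in W$ that hears one of them records it as $y(u)$ and leaves $W$.
\item The remaining set $W$ runs the $k$-selector.
\item Each $u\in W$ offers, through its proxy, the set of its heavy neighbors. For each $\theta=1,2,4,\dots,k$, each group sweeps with budget $4\lambda$, starting from an empty list. It accepts an offer that has at least $\theta$ nodes outside the list, and adds them to the list.
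\item Each group takes the nodes $u$ accepted in any of these sweeps. By Lemma \ref{lem:selector}(b) it computes $O(L^2)$ subsets of them such that every node it has listed has exactly one neighbor in some subset. The accepted nodes are told through their proxies. The groups then run the $\lambda$-selector on their names. Each round is expanded to $O(L^2)$ rounds, in which the subsets of the selected groups transmit in turn.
\end{enumerate}
Step 4 informs every listed node $y$. Indeed, the groups that listed $y$ are exactly those with an accepted node adjacent to $y$, and the selector isolates one of them.

Let $Y$ be the set of heavy neighbors of $W$ after step 1. All its nodes were uninformed when the repetition began. We claim that steps 2--4 inform at least half of them. Step 2 informs those with at most $k$ neighbors in $W$.

Consider the least $\theta$ in step 3 with $\theta\ge|Y|/(4\lambda)$. It exists since $|Y|\le k\lambda$. If some group exhausts its budget for this $\theta$, it lists all of $Y$. Otherwise each $u\in W$ has at most $\theta-1\le|Y|/(2\lambda)$ unlisted heavy neighbors. The number of unlisted nodes of $Y$ with more than $k$ neighbors in $W$ is then at most
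\[
\frac{|W|}{k}\cdot\frac{|Y|}{2\lambda}\le\frac{|Y|}2 .
\]
This proves the claim. So $|Y|$ at least halves from one repetition to the next, and in the end $y(u)$ is defined for every reached node $u$ with a heavy neighbor.

{\bf Stage 3: nominations.}
Each $u$ for which $y(u)$ is defined and unmarked offers the pair $(u,y(u))$ through its proxy. Each unmarked covered heavy node $y$ offers the pair $(y,y)$. The {\it set} of a pair $(u,y)$ is $\Gamma[u]\cup\Gamma[y]$.

Each group sweeps, accepting any pair whose set is disjoint from the sets it has already accepted. The sets have more than $k$ nodes each, so a group accepts at most $\lambda$ pairs. The nodes $y$ of the accepted pairs are the {\it nominees}. The nodes $u$ are told through their proxies and notify the nominees by polls. The polls of one group form one job, named after the group. Each nominee adopts the name of one group that nominated it.

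{\bf Stage 4: resolving conflicts between groups.}
The nominees run the $\lambda$-selector on their adopted names. No node is adjacent to two nominees with the same name, so all neighbors of nominees become informed.

Next each nominee makes one poll, and nominees with the same name form one job. The nominee asks for a neighbor that is used or {\it reserved}. If there is none, it {\it wins}, and its closing message reserves itself and all its neighbors for the rest of the window. By Lemma \ref{lem:polls}, the winners $y$ have pairwise disjoint sets $\Gamma[y]$. They have no used neighbors. Every other nominee is within distance $2$ of a winner or, by (I1), of a hub.

{\bf Stage 5: roll call.}
All winners that are heavy and unmarked transmit, in a single round, a list of $k$ of their neighbors. In the $i$-th of the next $k$ rounds, the $i$-th node of a list replies to its winner if it heard the list and is not used. A winner that receives all $k$ replies is appointed a hub and becomes marked. It transmits once more, and the nodes of its list become used and owned by it.

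In a good window every winner is appointed. In an arbitrary window, a node that replied is adjacent to only one of the nodes that sent lists. It therefore hears the last transmission exactly when that node is appointed. So (I1) and (I2) are preserved.

\medskip
Every stage takes $\tO(\lambda+k\ell)=\tO(\lambda)$ rounds. It remains to prove parts (a) and (b). By Stages 4 and 5, every nominee ends within distance $2$ of a hub. The set of every offered pair meets the set of an accepted pair $(u',y')$, and the latter set lies within distance $2$ of the nominee $y'$.

Let $y$ be a covered heavy node. If it is marked, it is within distance $5$ of a hub by (I2). Otherwise it offers $(y,y)$, so it is within distance $3$ of a nominee, and again within distance $5$ of a hub. This proves (b), which is trivial for an active hub.

For (a), the node $v$ is covered after Stage 1, so it is informed and belongs to the set $X$ of Stage 2. If $v'$ is light, it is reached, and hence informed. If $v'$ is heavy and the segment has length at most $1$, then $v'$ is covered in Stage 1 and the previous paragraph applies.

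Otherwise let $u$ be the last inner node of the segment. It is reached and is adjacent to the heavy node $v'$, so $y(u)$ is defined. If $y(u)$ is marked, then $v'$ is within distance $2+5=7$ of a hub. If not, the pair $(u,y(u))$ is offered, and its set lies within distance $2$ of $u$. So $u$ is within distance $4$ of a nominee, and $v'$ is within distance $1+4+2=7$ of a hub. This completes the proof of Lemma \ref{lem:window}. \qedsymb

\end{document}
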